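\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\M}{{\mathcal M}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Pol}{{\mathcal P}}
\newcommand{\ol}{\overline}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Fully nonlinear equations on groups of step two]{Local regularity for fully nonlinear equations on Carnot groups of step two}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove interior estimates for viscosity solutions of uniformly subelliptic equations $F(p,D^2_Hu)=f$ on the Heisenberg group and on every other Carnot group of step two, with no restriction on the ellipticity ratio. For continuous coefficients we get Harnack's inequality and $C^{1,\alpha}$ regularity. For concave or convex equations with H\"older continuous data we get $C^{2,\alpha}$ regularity, which is the Evans--Krylov theorem in this setting. The proofs rest on a coupling argument and do not need a subelliptic Krylov--Safonov theory.
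\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The subject of this paper is the interior regularity of viscosity solutions to
\begin{equation}\label{eq:main}
F(p,D^2_Hu)=f(p)
\end{equation}
on a Carnot group of step two, the basic example being the Heisenberg group. Here $D^2_Hu$ is the symmetrized horizontal Hessian, and $F$ is uniformly elliptic with arbitrary constants $0<\lambda\le\Lambda$. We begin with the equation $F(D^2_Hu)=0$ and show that its solutions are locally Lipschitz continuous in the Euclidean sense, that is, also in the directions in which there is no diffusion. Then we let $F$ depend continuously on the point $p$, and prove Harnack's inequality (Theorem \ref{thm:harnack}) and the estimate
\[
\|u\|_{C^{1,\alpha}(B_{1/2})}\le C\big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}\big)
\]
in the intrinsic H\"older norm (Theorem \ref{thm:C1}). When $F$ is concave or convex and the data are H\"older continuous, we show that solutions are classical and satisfy
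\[
\|u\|_{C^{2,\alpha}(B_{1/2})}\le C\big(\|u\|_{L^\infty(B_1)}+\|f\|_{C^{0,\alpha}(B_1)}\big)
\]
(Theorem \ref{thm:C2}).

In $\R^n$ these are the theorems of Krylov and Safonov \cite{KS}, Evans \cite{E}, Krylov \cite{K82} and Caffarelli \cite{C}, see \cite{CC}. Their proofs start from the Alexandrov--Bakelman--Pucci estimate. Finding a counterpart of that estimate, or of the Krylov--Safonov theorem, is a long-standing problem already on the Heisenberg group, see \cite{DGN,GT}. This has been the obstacle to a regularity theory for \eqref{eq:main}.

Our starting point is the method that Parviainen and Ruosteenoja \cite{PR} used for time-dependent tug-of-war games, building on \cite{LPS,LP}. They run the game from two points at once, couple the moves so that a comparison function of the pair decreases on average, and then derive Harnack's inequality from the resulting continuity estimate. Equation \eqref{eq:main} also describes a zero sum game, in which the players choose the covariance of a horizontal noise. If the two tokens are separated horizontally, then mirroring the noise and using a concave comparison function works as in the Euclidean case. If one token lies above the other, no horizontal move brings them closer to first order, and concavity is of no use. In that case we give the second token a slightly rotated copy of the noise of the first. Through the group law this creates a vertical drift of first order in the angle, at a cost of second order. In the proof this appears as a simple fact: a symmetric matrix cannot be close to a nonzero skew-symmetric one.

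For concave equations we repeat the argument with three tokens and obtain Euclidean semiconcavity. The two estimates imply that blow-up limits are affine in the vertical variables. Up to a linear term, such limits solve a uniformly elliptic equation in the horizontal variables, to which the classical theory applies.

For linear equations with measurable coefficients, Harnack's inequality is known on Heisenberg and H-type groups under Cordes--Landis conditions, which restrict $\Lambda/\lambda$. See Guti\'errez and Tournier \cite{GT}, Tralli \cite{T}, and Abedin, Guti\'errez and Tralli \cite{AGT}, as well as Domokos and Manfredi \cite{DM} for Cordes estimates. Linear equations with more regular coefficients can be treated by freezing them \cite{X,BB}, but for nonlinear $F$ the frozen equation is itself the problem. Doubling of variables was used on the Heisenberg group by Ferrari and Vecchi \cite{FV}, for equations with a zeroth order term on the whole group, and by Liu, Manfredi and Zhou \cite{LMZ}, to propagate the regularity of initial data. Krylov's estimates for degenerate Bellman equations \cite{K89} likewise rely on regular boundary data. To our knowledge, even an interior H\"older estimate for $F(D^2_Hu)=0$ with arbitrary $\Lambda/\lambda$ was open on the first Heisenberg group. We do not treat merely measurable coefficients or groups of step three and higher.

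Several ingredients have earlier sources. Mirror coupling is due to Lindvall and Rogers \cite{LR}. Its viscosity form, and the tripling of variables, are due to Ishii and Lions \cite{IL}. Ben Arous, Cranston and Kendall \cite{BCK} coupled Brownian motions on the Heisenberg group, and Kendall \cite{Ke} used rotations of the noise to couple L\'evy areas. Rotations also occur in Krylov's quasiderivatives \cite{K89}. In the linear theory, the skew-symmetric part of the horizontal Hessian controls the vertical derivatives in the curvature-dimension inequality of Baudoin and Garofalo \cite{BG}.

Section \ref{sec:prel} contains the notation and the standard tools. The Lipschitz estimate is proved in Section \ref{sec:lip}, and the H\"older and Harnack estimates for variable coefficients in Section \ref{sec:holder}. Section \ref{sec:C1} deals with the horizontal gradient. Sections \ref{sec:semi} and \ref{sec:C2} are devoted to concave equations. The derivatives of the comparison functions are computed in the Appendix.

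\section{Preliminaries}\label{sec:prel}

In exponential coordinates, a Carnot group of step two is $\G=\R^m\times\R^k$ with the product
\[
(x,y)(x',y')=\Big(x+x',\,y+y'+\frac12[x,x']\Big),
\]
where $[\cdot,\cdot]:\R^m\times\R^m\to\R^k$ is bilinear and skew-symmetric, and its values span $\R^k$. The last condition means that
\[
\kappa:=\min_{|\tau|=1}\ \max_{|d|=|e|=1}\tau\cdot[d,e]>0.
\]
We write $|\cdot|$ for Euclidean norms of vectors and for operator norms of matrices. We have $p^{-1}=-p$, and the dilations $\delta_t(x,y)=(tx,t^2y)$ are automorphisms. Let
\[
\|(x,y)\|=(|x|^4+|y|^2)^{1/4},\qquad \dist(p,q)=\|q^{-1}p\|.
\]
After rescaling $y$ we may assume that $|[x,x']|\le|x||x'|$. Then the vector $(2x\cdot x',\frac12[x,x'])$ has length at most $2|x||x'|$, which gives $\|pq\|\le\|p\|+\|q\|$. Thus $\dist$ is a left invariant metric. Its open balls $B_t(p)$ are convex in the Euclidean sense, and we put $B_t=B_t(0)$.

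For $h\in\R^m$ we abbreviate the product $p\,(h,0)$ by $p*h$. The horizontal gradient $\nabla_H\vp(p)$ and Hessian $D^2_H\vp(p)$ are the gradient and the Hessian of $h\mapsto\vp(p*h)$ at $h=0$. Their entries are $X_i\vp$ and $\frac12(X_iX_j+X_jX_i)\vp$, where $X_1,\dots,X_m$ are the left invariant horizontal vector fields. The map $h\mapsto p*h$ is affine, so Euclidean affine functions have zero horizontal Hessian. If $q^{-1}p=(\xi,\zeta)$, then
\begin{equation}\label{eq:motion}
(q*sh')^{-1}(p*sh)=\Big(\xi+s(h-h'),\ \zeta+\frac s2[\xi,h+h']+\frac{s^2}2[h,h']\Big).
\end{equation}
The $C^{j,\alpha}$ norm of $u$ is the sum of the supremum norms of $X_{i_1}\cdots X_{i_l}u$ for $0\le l\le j$ and of the $\alpha$-H\"older seminorms, with respect to $\dist$, of those with $l=j$.

For a symmetric $m\times m$ matrix $A$ we write $A[h]=Ah\cdot h$. The Pucci operators are $\M^+(A)=\Lambda\tr A^+-\lambda\tr A^-$ and $\M^-(A)=-\M^+(-A)$. Let $\F_1$ be the class of functions $F$ on symmetric matrices such that
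\[
F(0)=0,\qquad \M^-(A-B)\le F(A)-F(B)\le\M^+(A-B),
\]
and let $\F_2$ consist of the concave members of $\F_1$. Both classes are compact under locally uniform convergence and invariant under $F\mapsto tF(\cdot/t)$, $t>0$. In \eqref{eq:main} we always assume that $f$ is bounded and continuous, that $F(p,\cdot)\in\F_1$ for each $p$, and that
\begin{equation}\label{eq:modulus}
|F(p,A)-F(q,A)|\le\vartheta(\dist(p,q))\,|A|
\end{equation}
for a modulus of continuity $\vartheta$. Constants that depend only on $\G,\lambda,\Lambda$ are called \emph{universal}. Unless stated otherwise, $C$ denotes such a constant.

Equations and inequalities are understood in the viscosity sense \cite{CIL}. Thus an upper semicontinuous $u$ is a subsolution of
\begin{equation}\label{eq:const}
F(D^2_Hu)=0
\end{equation}
if $F(D^2_H\vp(p))\ge0$ whenever $\vp\in C^2$ touches $u$ from above at $p$. Solutions are continuous by definition. We call a continuous function $u$ an \emph{$\eps$-solution for $F\in\F_1$} if
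\[
-\eps(1+|D^2_Hu|)\le F(D^2_Hu)\le\eps(1+|D^2_Hu|),
\]
where the first inequality is tested from above and the second from below. A solution of \eqref{eq:main} in $B_1$ is an $\eps$-solution for $F(0,\cdot)$ if $\vartheta(1)\le\eps$ and $|f|\le\eps$. If $u$ is an $\eps$-solution and $t^2\le S$, then so is $S^{-1}u(p_0\delta_t\,\cdot)$, for a rescaled operator. If $u_i$ are uniformly bounded $\eps_i$-solutions for $F_i$, with $\eps_i\to0$ and $F_i\to F$, then their upper and lower relaxed limits are a subsolution and a supersolution of \eqref{eq:const}. Each of these two conclusions uses only the corresponding inequality, see \cite[Section 6]{CIL}.

We use the theorem on sums in the following form.

\begin{lemma}\label{lem:sums}
Let $F\in\F_1$ and $c_1,\dots,c_l\ne0$. Let $u_i$ be a subsolution of \eqref{eq:const} if $c_i>0$ and a supersolution if $c_i<0$. Suppose that $\sum c_iu_i(p_i)-\vp(p_1,\dots,p_l)$ has a local maximum at $(p_1,\dots,p_l)$, where $\vp\in C^2$. Then for each $\nu>0$ there are symmetric matrices $A_i$ such that $c_iF(A_i)\ge0$ and
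\[
\sum_ic_iA_i[h_i]\le\frac{d^2}{ds^2}\Big|_{s=0}\vp(p_1*sh_1,\dots,p_l*sh_l)+\nu\sum_i|h_i|^2
\]
for all $h_1,\dots,h_l\in\R^m$.
\end{lemma}

\begin{proof}
Apply \cite[Theorem 3.2]{CIL} in Euclidean coordinates, and restrict the resulting quadratic forms to the vectors $(h_i,\frac12[x_i,h_i])$, where $p_i=(x_i,y_i)$. These are the velocities of the straight lines $s\mapsto p_i*sh_i$. They depend continuously on $p_i$, so the viscosity inequalities pass to the closures of the jets.
\end{proof}

The second part of the next lemma is the algebraic form of the rotation coupling.

\begin{lemma}\label{lem:matrix}
Let $P$ and $S$ be symmetric matrices, $a,b>0$ and $\tau\in\R^k$.
\begin{enumerate}
\item[(i)] If $P\le aI$ and $\M^+(P)\ge0$, then $|P|\le Ca$.
\item[(ii)] If $Sd\cdot e\le a|d|^2+b|e|^2+\tau\cdot[d,e]$ for all $d,e\in\R^m$, then $\kappa|\tau|\le2\sqrt{ab}$.
\end{enumerate}
\end{lemma}

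\begin{proof}
In (i) we have $\lambda\tr P^-\le\Lambda\tr P^+\le m\Lambda a$. In (ii), replace $(d,e)$ by $(\pm td,e/t)$ and optimize in $t>0$. For unit vectors this gives
\[
|Sd\cdot e-\tau\cdot[d,e]|\le2\sqrt{ab}.
\]
Exchanging $d$ and $e$ gives the same bound for $Sd\cdot e+\tau\cdot[d,e]$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:difference}
If $u$ and $v$ solve \eqref{eq:const}, then $\M^+(D^2_H(u-v))\ge0$.
\end{lemma}

\begin{proof}
Let $u-v-\vp$ have a strict local maximum at $p_0$. Then the function $u(p)-v(q)-\vp(p)-i|pq^{-1}|^2$ has local maximum points $(p_i,q_i)\to(p_0,p_0)$ as $i\to\infty$. Since $(p*h)(q*h)^{-1}=pq^{-1}$, Lemma \ref{lem:sums} with $h_1=h_2$ gives matrices such that $F(A)\ge0\ge F(B)$ and $A-B\le D^2_H\vp(p_i)+I/i$. As $\M^+(A-B)\ge0$, in the limit we get $\M^+(D^2_H\vp(p_0))\ge0$.
\end{proof}

We also need two known results. The first is the strong minimum principle of Bony \cite{Bo}. For the version for Pucci operators, see \cite{BaG}.

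\begin{lemma}\label{lem:strong}
Let $v\ge0$ be lower semicontinuous and satisfy $\M^-(D^2_Hv)\le0$ in a connected open subset of $\G$. If $v$ vanishes at one point, it vanishes identically.
\end{lemma}

The second follows by scaling from the Euclidean $C^{1,\alpha}$ and $C^{2,\alpha}$ estimates \cite[Corollary 5.7 and Theorem 6.6]{CC}.

\begin{lemma}\label{lem:euclid}
Let $j\in\{1,2\}$ and $F\in\F_j$. If $F(D^2u)=0$ in $\R^m$ and $u(x)=O(1+|x|^j)$, then $u$ is a polynomial of degree at most $j$.
\end{lemma}

Finally, we describe how the comparison functions are localized. We use the weight
\[
r(q)=1-\|q\|^4,\qquad q\in B_1,
\]
and measure the position of $p$ relative to $q$ by $\delta_{1/r(q)}(q^{-1}p)$. Given $q_0\in B_1$ and $r_0=r(q_0)$, we \emph{normalize at $q_0$} by replacing $u$ with $u(q_0\delta_{r_0}\cdot)$ and $r$ with $r_0^{-1}r(q_0\delta_{r_0}\cdot)$. This leaves the relative positions unchanged. A solution of \eqref{eq:const} in $B_2$ becomes a solution in a set containing $B_1$, for an operator of the same class, and the new weight satisfies
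\begin{equation}\label{eq:weight}
r(0)=1,\qquad|\nabla_Hr(0)|+|D^2_Hr(0)|\le C.
\end{equation}

\section{Lipschitz estimate for constant coefficients}\label{sec:lip}

In this section $F$ does not depend on the point. We state the estimate for an ordered pair consisting of a subsolution and a supersolution, since this is what we need for variable coefficients. The case $u=v$ shows that solutions are locally Lipschitz continuous in the Euclidean sense.

The comparison function has two terms. The first one behaves like the vertical distance and drives the rotation coupling. The second one is strictly concave in the horizontal distance and drives the mirror coupling. It carries a small factor $\mu$, which makes rotations cheap.

\begin{theorem}\label{thm:lip}
Let $F\in\F_1$. Let $u$ and $-v$ be bounded and upper semicontinuous on $\ol B_{2R}$, and let $u$ be a subsolution and $v$ a supersolution of \eqref{eq:const} in $B_{2R}$. Suppose that $u\le v$ and $\sup u-\inf v\le S$, where $S>0$. Then for $p,q\in B_{R/2}$ with $q^{-1}p=(\xi,\zeta)$,
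\[
u(p)-v(q)\le CS\Big(\frac{|\xi|}R+\frac{|\zeta|}{R^2}\Big).
\]
\end{theorem}

\begin{proof}
By scaling, let $R=S=1$. The function $\omega(t)=t/(1+\sqrt t)$ satisfies
\[
0<\omega'\le1,\qquad\omega''(t)=-\frac{3+\sqrt t}{4\sqrt t\,(1+\sqrt t)^3}.
\]
Fix a smooth positive function $n$ on $\G\setminus\{0\}$ such that $n(tw)=tn(w)$ for $t>0$ and $n(\xi,\zeta)=|\xi|$ when $|\zeta|<2|\xi|$. Put $n(0)=0$. For $\mu\in(0,1)$, define
\[
N(w)=\|w\|^2+\mu\,\omega(n(w)),\qquad\vp(p,q)=N\big(\delta_{1/r(q)}(q^{-1}p)\big).
\]
We will choose first $\mu$ small and then $L\ge4\mu^{-2}$ large, both universal, so that
\begin{equation}\label{eq:lipclaim}
\Theta(p,q):=u(p)-v(q)-L\vp(p,q)\le0\qquad\text{in }\ol B_2\times B_1.
\end{equation}
This proves the theorem, since $\vp(p,q)\le C|q^{-1}p|$ for $p,q\in B_{1/2}$. Below, $C$ does not depend on $\mu$ or $L$.

Assume that $\sup\Theta>0$. Where $\Theta>0$, we have $\vp\le1/L$, and hence $\dist(p,q)\le r(q)/2$. Along a maximizing sequence, $\dist(p,q)$ stays away from zero, by semicontinuity and $u\le v$. Thus $r(q)$ stays away from zero too, and the supremum is attained at a pair of distinct points $p\in B_2$, $q\in B_1$. We normalize at $q$. Then $q=0$, $p=(\xi,\zeta)$, and
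\[
0<\rho:=|p|\le2L^{-1/2}\le\mu.
\]

Given $d,e\in\R^m$, move the two points along $p*s(e+d/2)$ and $q*s(e-d/2)$. By \eqref{eq:motion}, $q^{-1}p$ moves along
\begin{equation}\label{eq:pairmotion}
\Big(\xi+sd,\ \zeta+s[\xi,e]+\frac{s^2}2[d,e]\Big).
\end{equation}
Let $\vp''(d,e)$ be the second derivative of $\vp$ along this motion at $s=0$. We apply Lemma \ref{lem:sums} and divide the matrices by $L$. This gives symmetric $A,B$ such that $P:=A-B$ satisfies $\M^+(P)\ge0$ and
\begin{equation}\label{eq:pair}
P[e]+\frac14P[d]+(A+B)d\cdot e\le\vp''(d,e)+\rho(|d|^2+|e|^2)
\end{equation}
for all $d,e$.

Suppose first that $|\xi|<|\zeta|$. We check in the Appendix that for small $\mu$ there is $\tau\in\R^k$ with $|\tau|\ge\frac12$ such that
\begin{equation}\label{eq:rotation}
\vp''(d,e)\le C\frac\mu\rho|d|^2+C\rho|e|^2+\tau\cdot[d,e].
\end{equation}
Taking $d=0$ in \eqref{eq:pair}, we get $P\le C\rho I$, so $|P|\le C\rho$ by Lemma \ref{lem:matrix}(i). Since $\rho\le\mu/\rho$, inequality \eqref{eq:pair} now gives
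\[
(A+B)d\cdot e\le C\frac\mu\rho|d|^2+C\rho|e|^2+\tau\cdot[d,e].
\]
By Lemma \ref{lem:matrix}(ii), $\kappa/2\le C\sqrt\mu$. We fix $\mu$ so small that this is false.

Suppose next that $|\zeta|\le|\xi|$, so that $\xi\ne0$. For large $L$, the computation in the Appendix gives
\begin{equation}\label{eq:mirror}
\vp''(0,e)\le C|e|^2,\qquad\vp''\Big(\frac\xi{|\xi|},0\Big)\le C+\frac\mu4\,\omega''(|\xi|).
\end{equation}
The first inequality, \eqref{eq:pair} and Lemma \ref{lem:matrix}(i) imply $|P|\le C$. The second one then implies $\mu\,\omega''(|\xi|)\ge-C$. Since $|\xi|\le2L^{-1/2}$ and $\omega''(t)\to-\infty$ as $t\to0$, this is false when $L$ is large. Hence \eqref{eq:lipclaim} holds.
\end{proof}

\section{H\"older and Harnack estimates for variable coefficients}\label{sec:holder}

We first prove a H\"older estimate for $\eps$-solutions, which supplies the compactness needed in the rest of the paper. Harnack's inequality is derived from it in the second subsection.

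\subsection{H\"older continuity}
We argue by blow-up. Since no modulus of continuity is known in advance, the rescaled functions need not converge. However, their relaxed limits can be arranged to form an ordered pair, and Theorem \ref{thm:lip} applies to such pairs.

\begin{theorem}\label{thm:holder}
There are universal $\eps_0>0$ and $C$ with the following property. If $u$ is an $\eps_0$-solution in $B_1$ for some $F\in\F_1$ and $|u|\le1$, then
\[
|u(p)-u(q)|\le C\dist(p,q)^{1/2}\qquad\text{for }p,q\in B_{1/2}.
\]
\end{theorem}

\begin{proof}
Otherwise there are $1/i$-solutions $u_i$ with $|u_i|\le1$ for which the estimate fails with $C=4i$. For $p,q\in B_{3/4}$, let $\varrho(p,q)=\frac34-\max\{\|p\|,\|q\|\}$. If $\sigma_i>0$ is small enough, then
\[
K_i:=\sup_{p\ne q\in B_{3/4}}\big(u_i(p)-u_i(q)-\sigma_i\big)\Big(\frac{\varrho(p,q)}{\dist(p,q)}\Big)^{1/2}>i.
\]
The supremum is finite, because $u_i$ is uniformly continuous in $B_{3/4}$. Choose $p_i,q_i$ at which the expression is at least $K_i/2$, and put
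\[
t_i=\dist(p_i,q_i),\qquad\varrho_i=\varrho(p_i,q_i),\qquad S_i=K_i(t_i/\varrho_i)^{1/2}.
\]
Then $S_i\le4$, so $t_i/\varrho_i\to0$. Also $t_i^2\le S_i$ for large $i$. Therefore
\[
V_i(p)=\frac{u_i(q_i\delta_{t_i}p)-u_i(q_i)}{S_i},\qquad U_i=V_i-\frac{\sigma_i}{S_i}
\]
are $1/i$-solutions for some $F_i\in\F_1$ in the ball of radius $\varrho_i/(2t_i)\to\infty$. In this ball, the definition of $K_i$ gives
\begin{equation}\label{eq:UV}
U_i(p)-V_i(q)\le2\dist(p,q)^{1/2}.
\end{equation}
Moreover, $V_i(0)=0$, and $U_i(z_i)\ge\frac12$ at a point with $\|z_i\|=1$. Along a subsequence, $z_i\to z$ and $F_i\to F$.

Fix $R>2$ and let $b=2(3R+1)^{1/2}$. By \eqref{eq:UV}, we have $U_i\le b$ and $V_i\ge-b$ in $B_{3R}$ for large $i$. Hence \eqref{eq:UV} also holds there for the bounded functions $\max\{U_i,-b\}$ and $\min\{V_i,b\}$. Let $U$ be the upper relaxed limit of the former and $V$ the lower relaxed limit of the latter. Since constants are solutions, $U$ is a subsolution and $V$ a supersolution of \eqref{eq:const}. By \eqref{eq:UV}, $U\le V$. Theorem \ref{thm:lip} gives
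\[
\frac12\le U(z)-V(0)\le\frac{Cb}R,
\]
which is false for large $R$.
\end{proof}

\subsection{Harnack's inequality}
As in \cite{LPS,PR}, we combine the H\"older estimate with a polynomial bound for the infimum over small balls. That bound comes from the next lemma.

\begin{lemma}\label{lem:growth}
There is a universal $\beta\ge1$ such that if $v\ge0$ is continuous and $\M^-(D^2_Hv)\le0$ in $B_{3t}(p)$, then
\[
\inf_{B_t(p)}v\le2^\beta\inf_{B_{2t}(p)}v.
\]
\end{lemma}

\begin{proof}
We may take $p=0$ and $t=1$. If the claim fails, there are such functions with $v_i\ge1$ in $B_1$ and $\inf_{B_2}v_i\to0$. The lower relaxed limit of $\min\{v_i,1\}$ is a nonnegative supersolution in $B_3$. It equals one in $B_1$ and vanishes at a point of $\ol B_2$, contrary to Lemma \ref{lem:strong}.
\end{proof}

\begin{theorem}\label{thm:harnack}
If $u\ge0$ solves \eqref{eq:main} in $B_1$, then
\[
\sup_{B_{1/2}}u\le C\Big(\inf_{B_{1/2}}u+\|f\|_{L^\infty(B_1)}\Big),
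\]
where $C$ depends only on $\G,\lambda,\Lambda$ and $\vartheta$.
\end{theorem}

\begin{proof}
We cover the connected set $\ol B_{1/2}$ by small balls and rescale. Thus it suffices to consider a solution $u\ge0$ in $B_{12}$ with $\vartheta(1)\le\eps_0$, and to prove that $\sup_{B_1}u\le CH$, where $H=\inf_{B_1}u+\|f\|_\infty$.

The function $v=u+\lambda^{-1}\|f\|_\infty(144-|x|^2)$ satisfies $v\ge u$ and $\M^-(D^2_Hv)\le0$. Let $p\in B_2$ and $0<t\le1$. We apply Lemma \ref{lem:growth} repeatedly, until the radius lies in $[3,6)$. The last ball contains $B_1$, so
\begin{equation}\label{eq:inf}
\inf_{B_t(p)}u\le Ct^{-\beta}H.
\end{equation}

Let $p_0$ maximize $(2-\|p\|)^\beta u(p)$ over $\ol B_2$. We may assume that the maximum is positive. With $t=(2-\|p_0\|)/2$, we have $u\le2^\beta u(p_0)$ in $B_t(p_0)$. For $\theta\in(0,\frac12)$, Theorem \ref{thm:holder} in $B_t(p_0)$ and \eqref{eq:inf} give
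\[
u(p_0)\le C(\theta t)^{-\beta}H+C\theta^{1/2}\big(2^\beta u(p_0)+\eps_0^{-1}\|f\|_\infty\big).
\]
For a small universal $\theta$ the term with $u(p_0)$ on the right can be absorbed. We get $t^\beta u(p_0)\le CH$, and the claim follows from the choice of $p_0$.
\end{proof}

\section{H\"older continuity of the horizontal gradient}\label{sec:C1}

Let $\Pol_0$ be the space of constants, $\Pol_1$ the space of affine functions of $x$, and $\Pol_2$ the space of functions $Q_0(x)+c\cdot y$, where $Q_0$ is a polynomial of degree at most two. These spaces are invariant under left translations and dilations, and their members have constant horizontal Hessian. When we speak of degrees, $y$ counts as having degree two.

The proofs of the $C^{1,\alpha}$ and $C^{2,\alpha}$ estimates follow the perturbation scheme of \cite{C}. For $j=1$ and $j=2$ respectively, they require the following two properties of all $F\in\F_j$.
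\begin{enumerate}
\item[(A$_j$)] If $u$ solves \eqref{eq:const} near the origin, then there is $Q\in\Pol_{j-1}$ such that $u(p)-Q(p)=O(\|p\|^j)$ as $p\to0$.
\item[(B$_j$)] If $u$ solves \eqref{eq:const} in $\G$ and $u(p)=O(1+\|p\|^j)$, then $u\in\Pol_j$.
\end{enumerate}

\begin{lemma}\label{lem:AB1}
Properties {\rm(A$_1$)} and {\rm(B$_1$)} hold.
\end{lemma}

\begin{proof}
Property (A$_1$) follows from Theorem \ref{thm:lip}. If $u$ is as in (B$_1$), we use the same theorem with $\xi=0$ and $S=O(R)$, and let $R\to\infty$. This shows that $u$ does not depend on $y$. As a function of $x$ it solves $F(D^2u)=0$, so it is affine by Lemma \ref{lem:euclid}.
\end{proof}

\begin{lemma}\label{lem:improve}
Let $j\in\{1,2\}$, and assume {\rm(A$_j$)} and {\rm(B$_j$)}. Then there are universal $\eps_j,\theta_j\in(0,\frac12)$ with the following property. If $u$ is an $\eps_j$-solution for $F\in\F_j$ in $B_1$ and $|u|\le1$, then there are $\theta\in[\theta_j,\frac12]$ and $Q\in\Pol_j$ such that
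\[
F(D^2_HQ)=0,\qquad|u-Q|\le\frac12\theta^j\quad\text{in }B_\theta.
\]
\end{lemma}

\begin{proof}
Suppose that $u_i,F_i$ are counterexamples for $\eps_j=\theta_j=1/i$. By Theorem \ref{thm:holder}, along a subsequence $F_i\to F\in\F_j$ and $u_i\to u$ uniformly in $B_{1/2}$, where $u$ solves \eqref{eq:const}. Take $Q_0\in\Pol_{j-1}$ from (A$_j$). The functions
\[
t^{-j}(u-Q_0)\circ\delta_t
\]
solve \eqref{eq:const} with the operators $t^{2-j}F(t^{j-2}\,\cdot)\in\F_j$, which equal $F$ if $j=2$. They are bounded by a fixed multiple of $\|p\|^j$ on balls that exhaust $\G$ as $t\to0$. By Theorem \ref{thm:lip}, they converge locally uniformly along a sequence $t\to0$. By (B$_j$) the limit $v$ belongs to $\Pol_j$, and for both values of $j$ we have $F(D^2_Hv)=0$.

Hence there are $\theta\in(0,\frac12)$ and $Q\in\Pol_j$ such that $F(D^2_HQ)=0$ and $|u-Q|\le\theta^j/4$ in $B_\theta$. By ellipticity there are $c_i\to0$ with $F_i(D^2_HQ+2c_iI)=0$, and $c_i=0$ if $j=1$. For large $i$, the radius $\theta$ and the polynomial $Q+c_i|x|^2$ satisfy the conclusion for $u_i$. This is a contradiction.
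\end{proof}

We define $\alpha_j\in(0,1)$ by $\theta_j^{\alpha_j}=\frac12$. Then $\frac12\theta^j\le\theta^{j+\alpha}$ whenever $\theta\ge\theta_j$ and $0<\alpha\le\alpha_j$.

\begin{theorem}\label{thm:C1}
There is a universal $\alpha\in(0,1)$ such that every bounded solution $u$ of \eqref{eq:main} in $B_1$ satisfies
\[
\|u\|_{C^{1,\alpha}(B_{1/2})}\le C\big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}\big),
\]
where $C$ depends only on $\G,\lambda,\Lambda$ and $\vartheta$.
\end{theorem}

\begin{proof}
Let $j=1$ and $\alpha=\alpha_1$. We keep the letter $j$ in the steps that will be used again in Section \ref{sec:C2}. We translate a given point of $B_{1/2}$ to the origin, dilate by a fixed factor, and divide $u$ by a multiple of $\|u\|_\infty+\|f\|_\infty$. After this, $u$ is an $\eps_1$-solution for $F_0=F(0,\cdot)$ in $B_1$, and $|u|\le1$.

We construct $Q_i\in\Pol_j$ and radii $t_i$, with $t_0=1$ and $\theta_j\le t_{i+1}/t_i\le\frac12$, such that
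\begin{equation}\label{eq:iterate}
|u-Q_i|\le t_i^{j+\alpha}\qquad\text{in }B_{t_i}.
\end{equation}
Take $Q_0=0$. Given $Q_i$ and $t=t_i$, the function $t^{-1-\alpha}(u-Q_i)\circ\delta_t$ is bounded by one in $B_1$, and it is an $\eps_1$-solution for $t^{1-\alpha}F_0(t^{\alpha-1}\cdot)$. Lemmas \ref{lem:AB1} and \ref{lem:improve} give $t_{i+1}=\theta t_i$ and $Q_{i+1}$.

By \eqref{eq:iterate}, the coefficients of degree $l$ of $Q_{i+1}-Q_i$ are bounded by $Ct_i^{j+\alpha-l}$. Thus $Q_i$ converges to some $Q\in\Pol_j$ with bounded coefficients, and $|u(q)-Q(q)|\le C\|q\|^{j+\alpha}$ in $B_1$.

We return to the original coordinates, keeping the normalization of the size of $u$. For each $p\in B_{1/2}$ we have found $Q^p\in\Pol_j$ with bounded coefficients such that
\[
|u(pq)-Q^p(q)|\le C\|q\|^{j+\alpha}
\]
for $q$ in a fixed ball about the origin. If also $pq\in B_{1/2}$ and $q$ is small, then the polynomials $Q^p(q\,\cdot)$ and $Q^{pq}$ differ by at most $C\|q\|^{j+\alpha}$ in $B_{\|q\|}$. Hence their horizontal derivatives of order $l\le j$ at the origin differ by at most $C\|q\|^{j+\alpha-l}$. It follows by induction on $l$ that the horizontal derivatives of $u$ up to order $j$ exist at $p$ and agree with those of $Q^p$ at the origin. The case $l=j$ of the same bound gives their H\"older continuity.
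\end{proof}

\section{Semiconcavity for concave equations}\label{sec:semi}

When $F$ is concave, we compare the values at two points $p,q$ with the value at a third point $o$ near their midpoint. A rotation of the noise does not keep $o$ exactly at the midpoint, so we allow a defect and penalize it. The role of the mirror coupling is taken over by the term $(u(p)-u(q))^2$. It is a finite difference version of the gradient term in Bernstein's method for second derivatives, see \cite[Chapter 9]{CC}.

\begin{theorem}\label{thm:semi}
Let $F\in\F_2$, and let $u\in C(\ol B_{2R})$ solve \eqref{eq:const} in $B_{2R}$. If $w=(\xi,\zeta)$ and the points $o$, $ow$, $ow^{-1}$ lie in $B_{R/2}$, then
\[
u(ow)+u(ow^{-1})-2u(o)\le C\|u\|_{L^\infty(B_{2R})}\Big(\frac{|\xi|^2}{R^2}+\frac{|\zeta|^2}{R^4}\Big).
\]
\end{theorem}

\begin{proof}
By scaling, let $R=1$ and $|u|\le1$. For $o\in B_1$ and distinct $p,q\in\ol B_2$, put
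\[
w=(\xi,\zeta)=\frac{o^{-1}p-o^{-1}q}2,\qquad\eta=\frac{o^{-1}p+o^{-1}q}2,
\]
where sums and differences are Euclidean. Let $\hat w=(\hat\xi,\hat\zeta)$ and $\hat\eta$ be the images of $w$ and $\eta$ under $\delta_{1/r(o)}$. Define
\[
W=\mu|\hat\xi|^2+|\hat\zeta|^2,\qquad\Psi=LW+\frac{|\hat\eta|^2}W,
\]
and
\[
\Theta(p,q,o)=u(p)+u(q)-2u(o)+(u(p)-u(q))^2-\Psi(p,q,o).
\]
We show that $\Theta\le0$ if first $\mu\in(0,1)$ is chosen small and then $L\ge\mu^{-2}$ large. The theorem follows by taking $\eta=0$. Again, $C$ does not depend on $\mu$ or $L$.

Assume that $\sup\Theta>0$. Where $\Theta>0$, we have
\begin{equation}\label{eq:small}
LW\le8,\qquad|\hat\eta|^2\le8W,
\end{equation}
so $p,q\in B_{r(o)/8}(o)$ when $L$ is large. If $r(o)\to0$ or $W\to0$ along a sequence of such triples, then the distances from $p$ and $q$ to $o$ tend to zero, and $\Theta\to0$. Hence the supremum is attained at an interior triple with $W>0$.

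We normalize at $o$. Then $o=0$, $p=w+\eta$ and $q=-w+\eta$, and $p,q\in B_{1/8}$. By Theorem \ref{thm:lip}, the Euclidean Lipschitz constant of $u$ in $B_{1/4}$ is at most $C$. Varying $\eta$ with $o$ and $w$ fixed, we deduce from the maximality that $|\eta|/W\le C$. With $\rho=|w|>0$ and $D=u(p)-u(q)$, we thus have, for large $L$,
\begin{equation}\label{eq:sizes}
\mu\rho^2\le W\le\rho^2,\qquad|\eta|\le CW,\qquad\rho\le\mu,\qquad|D|\le C\rho\le\frac14.
\end{equation}

Given $d,e\in\R^m$, move the three points along $p*s(e+d)$, $q*s(e-d)$ and $o*se$. Let $\Psi'(d,e)$ and $\Psi''(d,e)$ be the derivatives of $\Psi$ along this motion at $s=0$. In the Appendix we derive from \eqref{eq:small} and \eqref{eq:sizes} that
\begin{align}
|\Psi'(d,0)-2L\mu\,\xi\cdot d|&\le C\mu^{-1}\rho|d|,\label{eq:Psi1}\\
\Psi''(d,e)&\le L\big(C\mu|d|^2+C\rho^2|e|^2+2\zeta\cdot[d,e]\big).\label{eq:Psi2}
\end{align}
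By Theorem \ref{thm:C1}, $\nabla_Hu$ exists, and it is bounded by $C$ in $B_{1/4}$. Let $G=\nabla_Hu(p)-\nabla_Hu(q)$. The derivative of $\Theta$ along the motion with $e=0$ vanishes, so \eqref{eq:Psi1} and $|D|\le C\rho$ give
\begin{equation}\label{eq:G}
|G-2L\mu\xi|\le C\mu^{-1}\rho.
\end{equation}

In order to use Lemma \ref{lem:sums}, we bound the square in $\Theta$ from below. Write points near $p$ and $q$ as products $\tilde p=p\,(h_1,v_1)$ and $\tilde q=q\,(h_2,v_2)$, and put
\[
\tilde D=u(\tilde p)-u(\tilde q),\qquad\ell=\nabla_Hu(p)\cdot h_1-\nabla_Hu(q)\cdot h_2.
\]
By Theorems \ref{thm:lip} and \ref{thm:C1},
\[
\tilde D-D-\ell=O\big(|h_1|^{1+\alpha}+|h_2|^{1+\alpha}+|v_1|+|v_2|\big).
\]
Also $(\tilde D-D)^2\ge\frac12\ell^2-(\tilde D-D-\ell)^2$. Hence for each $\nu>0$ we have
\[
\tilde D^2\ge2D\tilde D-D^2+\frac12\ell^2-\nu(|h_1|^2+|h_2|^2)-C(|v_1|^2+|v_2|^2)
\]
near $(p,q)$, with equality at $(p,q)$. We may therefore replace the square in $\Theta$ by the right hand side and still have a local maximum. Now Lemma \ref{lem:sums} applies with the coefficients $1+2D$, $1-2D$ and $-2$. Along horizontal motions $v_1=v_2=0$. Taking $\nu$ small and using \eqref{eq:Psi2}, we obtain symmetric matrices with $F(A)\ge0$, $F(B)\ge0$ and $F(M)\le0$ such that
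\begin{equation}\label{eq:triple}
\begin{split}
P[e]+2Sd\cdot e+T[d]&+\big(\nabla_Hu(p)\cdot(e+d)-\nabla_Hu(q)\cdot(e-d)\big)^2\\
&\le L\big(C\mu|d|^2+C\rho^2|e|^2+2\zeta\cdot[d,e]\big),
\end{split}
\end{equation}
where
\[
T=(1+2D)A+(1-2D)B,\quad S=(1+2D)A-(1-2D)B,\quad P=T-2M.
\]
Since $F$ is concave, $F(T/2)\ge0$. Together with $F(0)=0$ and $F(M)\le0$, this gives $\M^+(T)\ge0$ and $\M^+(P)\ge0$.

Taking $e=0$ in \eqref{eq:triple} and using Lemma \ref{lem:matrix}(i), we get $|T|\le CL\mu$. Taking $d=0$, we get $P+G\otimes G\le CL\rho^2I$. By the same lemma $|P|\le CL\rho^2$, and then also $|G|^2\le CL\rho^2$. Inserting the bounds for $T$ and $P$ into \eqref{eq:triple} yields
\[
2Sd\cdot e\le L\big(C\mu|d|^2+C\rho^2|e|^2+2\zeta\cdot[d,e]\big).
\]
Lemma \ref{lem:matrix}(ii) now bounds $\zeta$, and \eqref{eq:G} bounds $\xi$:
\[
|\zeta|\le C\sqrt\mu\,\rho,\qquad|\xi|\le C\Big(\frac1{\mu\sqrt L}+\frac1{\mu^2L}\Big)\rho.
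\]
We choose $\mu$ so that the first bound is at most $\rho/4$, and then $L$ so that the second one is too. This contradicts $\rho=|(\xi,\zeta)|>0$.
\end{proof}

\section{Evans--Krylov estimate}\label{sec:C2}

It remains to verify the hypotheses of Lemma \ref{lem:improve} for $j=2$. Theorem \ref{thm:semi} gives only one-sided information. The other side comes from Harnack's inequality in (A$_2$), and from the strong minimum principle in (B$_2$).

\begin{lemma}\label{lem:AB2}
Properties {\rm(A$_2$)} and {\rm(B$_2$)} hold.
\end{lemma}

\begin{proof}
Let $u$ solve \eqref{eq:const} near the origin, with $F\in\F_2$. For $o=(x,y)$ and $w=(\xi,\zeta)$ we have $ow^{\pm1}=o\pm(\xi,\zeta+\frac12[x,\xi])$. By Theorem \ref{thm:semi}, there is therefore $K>0$ such that $u-K|p|^2$ is concave near the origin in the Euclidean sense. Hence there is a Euclidean affine function $\ell$ with $\ell(0)=u(0)$ and $u\le\ell+2Kt^2$ in $B_t$ for all small $t$. The nonnegative function $\ell+2Kt^2-u$ solves \eqref{eq:const} in $B_t$ with the operator $-F(-\,\cdot)\in\F_1$, and it equals $2Kt^2$ at the origin. By Theorem \ref{thm:harnack} and scaling, it is at most $CKt^2$ in $B_{t/2}$. Thus $u-\ell=O(\|p\|^2)$. Since $|y|\le\|(x,y)\|^2$, this proves (A$_2$).

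Let now $u$ be as in (B$_2$). Theorem \ref{thm:semi} with $\xi=0$ and $R\to\infty$ shows that $u$ is concave in $y$. Fix a unit vector $\tau\in\{0\}\times\R^k$, and note that $p\mapsto p+s\tau$ is a left translation. By concavity and the growth assumption, the limits
\[
a_\pm=\lim_{s\to\pm\infty}\frac{u(p+s\tau)}s
\]
exist and are finite. They do not depend on $p$. Indeed, Theorem \ref{thm:lip} with $R$ comparable to $|s|^{1/2}$ gives $u(p+s\tau)-u(s\tau)=O(|s|^{1/2})$ for fixed $p$. Concavity also gives
\begin{equation}\label{eq:slopes}
a_+\le\frac{u(p)-u(p-s\tau)}s\le a_-\qquad\text{for all }p\in\G,\ s>0.
\end{equation}

The functions $R^{-2}u\circ\delta_R$ solve the same equation as $u$. By Theorem \ref{thm:lip}, along a sequence $R\to\infty$ they converge locally uniformly to a solution $v$, and
\[
v(0)=0,\qquad v(\tau)=a_+,\qquad v(-\tau)=-a_-.
\]
The function $g(p)=a_--v(p)+v(p-\tau)$ is nonnegative by \eqref{eq:slopes}, and $g(0)=0$. By Lemma \ref{lem:difference}, $\M^-(D^2_Hg)\le0$. Lemma \ref{lem:strong} gives $g\equiv0$, and in particular $a_--a_+=g(\tau)=0$. By \eqref{eq:slopes}, $u$ has constant slope in the direction $\tau$.

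Since $\tau$ was arbitrary, $u(x,y)=u_0(x)+c\cdot y$ for some $c\in\R^k$. The second term has zero horizontal Hessian, so $F(D^2u_0)=0$ in $\R^m$. Lemma \ref{lem:euclid} shows that $u\in\Pol_2$.
\end{proof}

\begin{theorem}\label{thm:C2}
There is a universal $\alpha_2\in(0,1)$ such that the following holds for $0<\alpha\le\alpha_2$. Suppose that $F(p,\cdot)$ is concave for all $p$ or convex for all $p$, that \eqref{eq:modulus} holds with $\vartheta(t)=Kt^\alpha$, and that $f\in C^{0,\alpha}(B_1)$. Then every bounded solution $u$ of \eqref{eq:main} in $B_1$ satisfies
\[
\|u\|_{C^{2,\alpha}(B_{1/2})}\le C\big(\|u\|_{L^\infty(B_1)}+\|f\|_{C^{0,\alpha}(B_1)}\big),
\]
where $C$ depends only on $\G,\lambda,\Lambda,\alpha$ and $K$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:AB2}, Lemma \ref{lem:improve} holds for $j=2$, and we take $\alpha_2$ as defined after it. The convex case reduces to the concave one by considering $-u$. Let $0<\eps\le\lambda$ be a small number to be chosen. After translating, dilating and dividing as in the proof of Theorem \ref{thm:C1}, we may assume that $|u|\le\frac12$, $K\le\eps$ and $\|f\|_{C^{0,\alpha}(B_1)}\le\eps$. With $F_0=F(0,\cdot)$, we then have
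\begin{equation}\label{eq:frozen}
|F_0(D^2_Hu)-f(0)|\le\eps\|p\|^\alpha(1+|D^2_Hu|)
\end{equation}
in the viscosity sense.

We construct radii $t_i$ and $Q_i\in\Pol_2$ that satisfy \eqref{eq:iterate} with $j=2$, and also $F_0(D^2_HQ_i)=f(0)$. We start from $t_0=1$ and $Q_0=c|x|^2$, where $F_0(2cI)=f(0)$. By ellipticity, $|c|\le\frac12$. Suppose that the construction has been carried out up to the index $i$. By \eqref{eq:iterate}, $|D^2_HQ_{l+1}-D^2_HQ_l|\le Ct_l^\alpha$ for $l<i$. Hence $|D^2_HQ_i|\le C_1$, where $C_1$ depends only on $\alpha$ and universal constants. With $t=t_i$, put
\[
v=t^{-2-\alpha}(u-Q_i)\circ\delta_t,\qquad\tilde F(A)=t^{-\alpha}\big(F_0(D^2_HQ_i+t^\alpha A)-f(0)\big).
\]
Then $\tilde F\in\F_2$ and $|v|\le1$ in $B_1$. By \eqref{eq:frozen},
\[
|\tilde F(D^2_Hv)|\le\eps(1+C_1+|D^2_Hv|).
\]
We choose $\eps$ so that $\eps(1+C_1)\le\eps_2$. Lemma \ref{lem:improve} gives $\theta$ and $Q$ for $v$, and we set $t_{i+1}=\theta t$ and $Q_{i+1}=Q_i+t^{2+\alpha}Q\circ\delta_{1/t}$. This completes the induction. The last two paragraphs of the proof of Theorem \ref{thm:C1}, with $j=2$, now give the estimate.
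\end{proof}

\section*{Appendix}

Here we verify \eqref{eq:rotation}, \eqref{eq:mirror}, \eqref{eq:Psi1} and \eqref{eq:Psi2}. Primes denote derivatives at $s=0$ along the motion under consideration, and the constants in $O(\cdot)$ are universal.

We begin with the two points of Theorem \ref{thm:lip}. Let $\sigma=|d|+|e|$. By \eqref{eq:weight}, the weight $r=r(q)$ satisfies $r=1$, $r'=O(\sigma)$ and $r''=O(\sigma^2)$. For $\hat\xi=\xi/r$ and $\hat\zeta=\zeta/r^2$, formula \eqref{eq:pairmotion} gives
\begin{align*}
\hat\xi'&=d+O(\rho\sigma),&\hat\xi''&=O(|d|\sigma+\rho\sigma^2),\\
\hat\zeta'&=O(\rho\sigma),&\hat\zeta''&=[d,e]+O(\rho\sigma^2).
\end{align*}

Let $|\xi|<|\zeta|$, and put $g=(|\xi|^4+|\zeta|^2)^{1/2}$. Then $\rho/2\le|\zeta|\le g\le\sqrt2|\zeta|$, and
\[
g_\xi=O(\rho^2),\quad g_\zeta=\zeta/g,\quad|g_{\xi\xi}|+|g_{\xi\zeta}|=O(\rho),\quad g_{\zeta\zeta}=O(1/\rho).
\]
The function $\omega\circ n$ has gradient $O(1)$ and Hessian $O(1/\rho)$. Since $\rho\le\mu<1$, for $N=g+\mu\,\omega\circ n$ we get
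\[
N_\xi=O(\mu),\qquad|N_{\xi\xi}|+|N_{\xi\zeta}|=O(\mu/\rho),\qquad N_{\zeta\zeta}=O(1/\rho).
\]
Moreover, $\tau:=N_\zeta$ satisfies $\frac12\le|\tau|\le2$ when $\mu$ is small. By the chain rule,
\begin{align*}
\vp''&\le C\frac\mu\rho|\hat\xi'|^2+\frac C\rho|\hat\zeta'|^2+C\mu|\hat\xi''|+\tau\cdot\hat\zeta''\\
&\le C\frac\mu\rho|d|^2+C\mu|d|\sigma+C\rho\sigma^2+\tau\cdot[d,e].
\end{align*}
Using $\mu|d|\sigma\le\mu|d|^2/\rho+\rho\sigma^2$ and $\rho\le\mu/\rho$, we arrive at \eqref{eq:rotation}.

Let $|\zeta|\le|\xi|$. Near the maximum point, $\vp=g/r^2+\mu\,\omega(t)$ with $t=|\xi|/r$. The function $g=\|q^{-1}p\|^2$ is smooth for $p\ne q$, left invariant, and homogeneous of degree two under dilations. Hence $g'=O(g^{1/2}\sigma)$ and $g''=O(\sigma^2)$, so $(g/r^2)''=O(\sigma^2)$. Further,
\[
(\omega(t))''=\omega''(t)(t')^2+\omega'(t)\,t''.
\]
If $d=0$, then $t''=O(|e|^2)$, and we use $\omega''<0$. If $e=0$ and $d=\xi/|\xi|$, then $t(s)=(|\xi|+s)/r(s)$. Thus $t''=O(1)$, and $t'=1+O(\rho)\ge\frac12$ for large $L$. This proves \eqref{eq:mirror}.

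We turn to the three points of Theorem \ref{thm:semi}. Write $\eta=(\eta_1,\eta_2)\in\R^m\times\R^k$. Applying \eqref{eq:motion} to $o^{-1}p$ and $o^{-1}q$, we find
\[
\xi'=d,\qquad\zeta'=[\xi,e]+\frac12[\eta_1,d],\qquad\eta'=\Big(0,\ [\eta_1,e]+\frac12[\xi,d]\Big),
\]
and $\xi''=0$, $\zeta''=[d,e]$, $\eta''=0$. The weight $r=r(o)$ satisfies $r=1$, $r'=O(|e|)$ and $r''=O(|e|^2)$. Let $\Gamma=|d|+\rho|e|$. Since $\eta=O(\rho^2)$ by \eqref{eq:sizes},
\begin{align*}
\hat\xi'&=d+O(\rho|e|),&\hat\xi''&=O(|e|\Gamma),\\
\hat\zeta'&=O(\rho|e|+\rho^2|d|),&\hat\zeta''&=[d,e]+O(\rho|e|^2+\rho^2|d||e|),\\
\hat\eta'&=O(\rho\Gamma),&\hat\eta''&=O(\Gamma^2).
\end{align*}
Using $\rho\le\mu$, we obtain
\begin{align*}
W'&=2\mu\,\xi\cdot d+O(\rho^2|e|+\rho^3|d|),\\
W''&=2\zeta\cdot[d,e]+O(\mu|d|^2+\rho^2|e|^2).
\end{align*}
In particular, $W'=O(\rho\Gamma)$ and $W''=O(\Gamma^2)$. For $E=|\hat\eta|^2/W$, the bounds $|\eta|\le CW$ and $W\ge\mu\rho^2$ give
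\[
|E'|\le C(|\hat\eta'|+|W'|)\le C\rho\Gamma
\]
and
\[
|E''|\le C\Big(\frac{|\hat\eta'|^2+|W'|^2}W+|\hat\eta''|+|W''|\Big)\le\frac{C\Gamma^2}\mu.
\]
Recall that $\Psi=LW+E$. Since $L\rho^2\le8/\mu$ by \eqref{eq:small} and \eqref{eq:sizes}, the first derivatives give \eqref{eq:Psi1}. Since $\mu^{-1}\le L\mu$, the second derivatives give \eqref{eq:Psi2}.

\end{document}
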